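# Chaos in the Hénon–Heiles system at every small energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Poincaré sections of the Hénon–Heiles system suggest that it is integrable at low energy and becomes chaotic past a threshold. We prove that there is no such threshold. On every sufficiently small positive energy level the separatrices split, the flow has a horseshoe, and every analytic first integral is constant. The proof continues a hypothetical unsplit separatrix to complex zero energy. There it forces an integral over a triangle to vanish, and explicit estimates show that this integral is positive.

**Keywords:** Hamiltonian systems, Hénon–Heiles system, splitting of separatrices.

## I. Introduction

Hénon and Heiles [1] asked in 1964 whether the Hamiltonian

$$H=\tfrac12(p_x^2+p_y^2+x^2+y^2)+x^2y-\tfrac13y^3$$

has a conserved quantity besides the energy. For $0<E<1/6$ the level $H=E$ has a compact component $M_E$. Numerical sections of $M_E$ look regular when $E$ is small. Oliveira [2] describes them as a phase transition, with an integrable system at $E=1/24$ and a mixed one from $E=1/10$ on.

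Chaos has been proved near and above the escape energy $1/6$ [3–5]. Ziglin's method excludes a second global holomorphic integral [6], but gives no chaotic real orbit on a prescribed level. At low energy, the known results concern the formal integral [7], invariant tori [8], short periodic orbits [9] and long-time asymptotics [10]. To our knowledge, chaos has not been established even along a sequence of energies tending to zero.

**Theorem.** *There is $E_0>0$ such that, for every $0<E<E_0$:*

1. *the stable and unstable manifolds of the three short hyperbolic periodic orbits in $M_E$ cross;*
2. *the flow on $M_E$ has a horseshoe, and hence positive topological entropy;*
3. *every real-analytic first integral on $M_E$ is constant.*

No finite order of perturbation theory detects this splitting. Passing to a parameter-free complex problem is the approach of Lazutkin and his successors [11], and the difficulty is to show that the resulting Stokes constant is nonzero. Gelfreich and Sauzin [12] did this for the Hénon map using the Borel transform. For the three-body problem it was done with computer assistance [13]. Here an identity (Lemma 3) reduces the question to estimates that can be made by hand.

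Section II states the general results used. Section III gives the equations and their normal form. Section IV proves the theorem, and Section V concludes.

## II. Hamiltonian systems

We use three known facts.

**(F1) Normal form [7, 9].** Near an elliptic equilibrium, an analytic canonical change of variables tangent to the identity makes $H$ commute with its quadratic part up to any prescribed order. The change can be chosen to respect linear symmetries and time reversal.

**(F2) Crossings.** Suppose a smooth surface diffeomorphism has two saddles, and the unstable curve of each crosses the stable curve of the other topologically. Then there is a compact invariant set of positive entropy near this cycle [14], and hence a horseshoe nearby [15]. A horseshoe excludes nonconstant analytic integrals [16].

**(F3) Cauchy–Heine estimate [17].** Let $\Omega^\pm=\{\pm\operatorname{Im}s>S-|\operatorname{Re}s|\}$. Let $h^\pm$ be bounded holomorphic functions on $\Omega^\pm$, with values in a Banach space, such that $h^+-h^-=O(e^{-|\operatorname{Re}s|})$ on the overlap. Then they have a common asymptotic series $\sum h_ns^{-n}$. Each $h_n$ is an integral over a fixed circle plus integrals of $(h^+-h^-)s^{n-1}/2\pi i$ along two real rays. Hence $\|h_n\|=O(\Gamma(n))$ for $n\ge1$.

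## III. The Hénon–Heiles system

Put $z=-(y+ix)$, $w=-(y-ix)$ and $\mathcal D=-i\,d/dt$. The equations of motion become

$$\mathcal D^2z-z=w^2,\qquad \mathcal D^2w-w=z^2. \tag{1}$$

Let $a,b=(z\pm\mathcal Dz)/2$ and $c,d=(w\pm\mathcal Dw)/2$. Real points have $d=\bar a$ and $c=\bar b$. With

$$I=ad+bc,\qquad L=ad-bc,$$

we have $H=I+(z^3+w^3)/6$. The symmetries are the rotation $(z,w)\mapsto(\omega z,\omega^2w)$ with $\omega=e^{2\pi i/3}$, the reflection $z\leftrightarrow w$, and time reversal.

Give $a,b$ weight 1 and $c,d$ weight 2. Rotation-invariant monomials have weight divisible by 3, and the Poisson bracket lowers total weight by 3. The weight-3 part of $H$ is $I+z^3/6$. It is reduced to $I$ by a shear that fixes $a,b$ and turns $w$ into

$$c+d+\tfrac13(a^2+b^2)-2ab.$$

All other generating terms have weight at least 6, so they change the weight-6 part of $H$ only by a bracket with $I$. The weight-6 part of the normal form is therefore the resonant part of $w^3/6$ after the shear:

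$$\tfrac16(a^2d^2+b^2c^2)-2abcd-\tfrac{14}9(ab)^3 .$$

By the symmetries, the normal form is a polynomial in $I$, $L^2$ and $N=(ab)^3+(cd)^3$. Keeping the same letters for the normalizing coordinates,

$$H=I+\tfrac1{12}(7L^2-5I^2)-\tfrac{14}9N+k_1I^3+k_2IL^2+K_8(I,L^2,N)+O_{10}, \tag{2}$$

where $K_8$ has degree 8. The letters $z,w$ will always denote the original variables.

In the complex domain set $a=e^{\psi+\theta}$, $b=e^{\psi-\theta}$ and $\xi=e^{3\psi}$. Then

$$\mathcal D\theta=H_I,\qquad \mathcal D\psi=H_L,\qquad \mathcal DL=-H_\psi .$$

Write $E=2\varepsilon^2$ and $\rho=|\xi|^{1/3}$. For a small fixed $\delta$, consider the region

$$\varepsilon^3/3<|\xi|<\delta,\qquad |L|<6|\xi|,\qquad|\operatorname{Re}\theta|<2 .$$

Here $a,b,c,d=O(\rho)$, and a derivative in $I$ or $L$ costs a factor $O(\rho^{-2})$. Solving $H=E$ gives $I=E+O(\rho^4)$ and $cd=\varepsilon^4e^{-2\psi}+O(\rho^4)$. Uniformly in the region,

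$$\frac{d\xi}{d\theta}=\frac72\xi L+O(\rho^7),\qquad \frac{dL}{d\theta}=\frac{28}3\Big(\xi^2-\frac{\varepsilon^{12}}{\xi^2}\Big)+O(\rho^7). \tag{3}$$

These equations are holomorphic, single-valued in $\xi$, and $2\pi i$-periodic in $\theta$. Let $\mathcal P_E$ be their Poincaré map from $\theta=0$ to $\theta=2\pi i$.

At $E=0$ the estimates improve. For $I,L=O(\xi)$, a monomial of weight $3m$ is $O(\xi^m)$. The weight-9 terms of (2) are divisible by $I$, and $H=0$ gives $I=O(\xi^2)$. Thus

$$E=0:\qquad H_I=1+O(\xi^2),\quad\text{and both errors in (3) are }O(\xi^4). \tag{4}$$

Finally, set $\ell=\sqrt{8/3}$ and define $\alpha>0$ by $\alpha^3=2/(7\ell)=\sqrt6/14$.

## IV. Chaos in phase space

### A. A crossing or an invariant torus

**Lemma 1.** *There is $\kappa\in(1,1.2)$ such that, for each small $E>0$, either the conclusions of the theorem hold, or $\mathcal P_E$ has an invariant holomorphic graph $L=\Lambda_E(\xi)$ over $\varepsilon^3/\kappa<|\xi|<\kappa\varepsilon^3$. As $E\to0$ through energies of the second kind,*

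$$\varepsilon^{-3}\Lambda_E(\varepsilon^3\xi)\to-\ell(\xi+1/\xi)\quad\text{uniformly.}$$

*Proof.* Use the real coordinates

$$a=\sqrt{(I+L)/2}\;e^{i(\varphi+\chi)},\qquad b=\sqrt{(I-L)/2}\;e^{i(\varphi-\chi)},\qquad L=\varepsilon^3Y.$$

On bounded complex sets, (2) gives

$$\frac{d\varphi}{d\chi}=\varepsilon^3\big(\tfrac76Y+O(\varepsilon)\big),\qquad \frac{dY}{d\chi}=\varepsilon^3\big(-\tfrac{56}3\sin6\varphi+O(\varepsilon)\big).$$

The limiting pendulum has saddles at $\varphi_j=\pi/6+j\pi/3$ and separatrices $Y=\pm2\ell\cos3\varphi$.

Let $\mathcal F$ be the map from $\chi=0$ to $\chi=2\pi$. Its iterate of order $\lfloor\varepsilon^{-3}\rfloor$ converges to the time-$2\pi$ pendulum map on a complex neighbourhood of the separatrices. Apply the stable manifold theorem to this iterate (compare [18]). It shows that $\mathcal F$ has a saddle near each $\varphi_j$. Its stable and unstable curves are holomorphic graphs over a fixed complex neighbourhood of $[\varphi_j-\pi/4,\varphi_j+\pi/4]$, and they converge to the separatrices. Since $(\varphi,\chi)\sim(\varphi+\pi,\chi+\pi)$, these saddles give three periodic orbits.

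Let $Y^u$ be the unstable graph from $-\pi/6$. By the reversing symmetry $(\varphi,\chi)\mapsto(-\varphi,-\chi)$, the stable graph from $\pi/6$ is $Y^u(-\varphi)$. Their difference is analytic and odd. If it is not identically zero, the curves cross at $\varphi=0$. The reflection $(\varphi,Y)\mapsto(-\varphi,-Y)$ supplies the return crossing, and (F2) gives the theorem at this energy.

Otherwise the curves coincide. The spatial symmetries permute the six separatrix branches transitively, so all six are connections. The local graphs then join into an invariant, $2\pi/3$-periodic graph over a fixed complex strip, converging to $-2\ell\cos3\varphi$. Transport it by the flow to $\theta=0$. The relations $\theta=i\chi+O(\varepsilon)$ and $\psi=\log\varepsilon+i\varphi+O(\varepsilon^2)$ give the stated graph. ∎

From now on, **assume that the second alternative holds for a sequence $E_n\to0$.** We derive a contradiction.

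### B. Passage to zero energy

**Lemma 2.** *The map $\mathcal P_0$ has an invariant holomorphic graph, with $|\Lambda(\xi)|\le5|\xi|$, over a punctured disc about $\xi=0$.*

*Proof.* Let $r_n\le\delta/2$ be the largest radius such that $\Lambda_{E_n}$ extends to $\varepsilon_n^3/\kappa<|\xi|<r_n$ with $|\Lambda_{E_n}|\le5|\xi|$. Since $\ell(1+\kappa^2)<4$, we have $r_n\ge\kappa\varepsilon_n^3$. Invariance persists by analytic continuation. By Montel's theorem it suffices to exclude $r_n\to0$.

Suppose $r_n\to0$, and divide $\xi$ and $L$ by $r_n$. Along a subsequence, $\varepsilon_n^3/r_n\to\beta<1$ and the graphs converge to a graph $\tilde\Lambda$ over $\beta/\kappa<|\xi|<1$. By (3), the rescaled maps are $\mathrm{id}+2\pi r_n(\mathcal X+o(1))$, where

$$\mathcal X=i\big(\tfrac72\xi L,\ \tfrac{28}3(\xi^2-\beta^4\xi^{-2})\big).$$

The limit graph is tangent to $\mathcal X$, so $\tilde\Lambda^2-\ell^2(\xi^2+\beta^4\xi^{-2})$ is constant. If $\beta>0$, Lemma 1 determines the constant. If $\beta=0$, the bound $|\tilde\Lambda|\le5|\xi|$ does. In both cases $\tilde\Lambda=\pm\ell(\xi+\beta^2/\xi)$, which is defined for all $\xi\neq0$.

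Up to a real constant factor, the motion on this graph is $\dot\xi=-i(\xi^2+\beta^2)$. Consequently

$$\tfrac d{dt}|\xi|^2=2(|\xi|^2-\beta^2)\operatorname{Im}\xi .$$

The upper half-plane is backward invariant and the lower half-plane is forward invariant. Each point $\xi_0$ of the unit circle therefore moves, in one time direction, to a point $\xi_1$ with $\beta<|\xi_1|<1$, and $|\xi|$ decreases on the way.

Take the $n$-th graph over a small disc about $\xi_1$, and carry it back towards $\xi_0$ by $O(1/r_n)$ iterates of the rescaled map or its inverse. These iterates converge to the flow of $\mathcal X$. For large $n$ we obtain a holomorphic graph over a fixed disc centred at $\xi_0$, with $|L|<5|\xi|$.

This graph agrees with the old one on an open set, namely at points whose connecting orbits stay over the annulus. By the identity theorem they agree on the whole overlap. Finitely many such discs cover the unit circle. Two of them that meet do so in a convex set meeting the annulus, so the extensions are compatible. This contradicts the maximality of $r_n$. ∎

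Transporting this graph by (3) gives a periodic invariant surface

$$L=\lambda\xi+O(\xi^2),\qquad|\operatorname{Re}\theta|<2,$$

with $\lambda$ constant. Averaging the $\xi^2$ terms of the invariance equation gives $\lambda^2=\ell^2$. By time reversal we may take $\lambda=-\ell$.

On the surface write $L^2-\ell^2\xi^2=\gamma_3(\theta)\xi^3+\gamma_4(\theta)\xi^4+\cdots$. By (4), its derivative along orbits is $O(\xi^5)$. Hence $\gamma_3'=0$ and $\gamma_4'=\frac{21}2\ell\gamma_3$, and periodicity forces $\gamma_3=0$. So $L=-\ell\xi+O(\xi^3)$.

In the variable $u=\alpha^3/\xi$, the flow on the surface is therefore

$$\mathcal D(u,\theta)=(1,1)+\mathcal R(u,\theta),\qquad \mathcal R=O(u^{-2}). \tag{5}$$

By rotational symmetry, $u^{1/3}z$ and $u^{2/3}w$ are holomorphic at $u=\infty$. The first equals $2\alpha\cosh\theta$ there.

### C. A formal solution and an identity

For $S$ large, $s\in\Omega^\pm$ and $|\operatorname{Re}\theta|<3/2$, solve

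$$\Phi^\pm(s,\theta)=(s,\theta)-\int_0^{\pm i\infty}\mathcal R\big(\Phi^\pm(s+\tau,\theta+\tau)\big)\,d\tau .$$

The right side is a contraction with constant $O(1/S)$. Its solution satisfies $\Phi^\pm=\mathrm{id}+O(1/s)$ and conjugates $\partial_s+\partial_\theta$ to (5).

On a slightly smaller overlap, $(\Phi^-)^{-1}\circ\Phi^+-\mathrm{id}$ is annihilated by $\partial_s+\partial_\theta$. It is thus a $2\pi i$-periodic holomorphic function of $s-\theta$. It tends to zero as $\operatorname{Re}s\to\pm\infty$, so it is $O(e^{-|\operatorname{Re}s|})$.

Apply (F3) to $s^{1/3}z\circ\Phi^\pm$ and $s^{2/3}w\circ\Phi^\pm$ on $|\operatorname{Re}\theta|\le1$. We obtain a formal solution of (1) with $\mathcal D=\partial_s+\partial_\theta$:

$$z=\sum Z_{k,n}e^{k\theta}s^{-n-1/3},\qquad w=\sum W_{k,n}e^{k\theta}s^{-n-2/3},$$

$$\sum_k\big(|Z_{k,n}|+|W_{k,n}|\big)=O(\Gamma(n)). \tag{6}$$

Here $Z_{\pm1,0}=\alpha$ and the other $Z_{k,0}$ vanish. Translating $s$ beforehand, we arrange that $Z_{1,1}+Z_{-1,1}=0$. The coefficients satisfy

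$$\begin{aligned}(k^2-1)Z_{k,n}-2k(n-\tfrac23)Z_{k,n-1}+(n-\tfrac23)(n-\tfrac53)Z_{k,n-2}&=(W^2)_{k,n-1},\\ (k^2-1)W_{k,n}-2k(n-\tfrac13)W_{k,n-1}+(n-\tfrac13)(n-\tfrac43)W_{k,n-2}&=(Z^2)_{k,n},\end{aligned} \tag{7}$$

where the squares are Cauchy products in both indices.

These equations determine every coefficient. At order zero,

$$W_{0,0}=-2\alpha^2,\qquad W_{\pm1,0}=\pm\frac1{7\alpha},\qquad W_{\pm2,0}=\frac{\alpha^2}3 .$$

Modes $k\ne\pm1$ are found directly. The equations with $k=\pm1$ and index $n+1$ then give linear systems for the pairs

$$(Z_{1,n}+Z_{-1,n},\ W_{1,n}-W_{-1,n})\quad\text{and}\quad(Z_{1,n}-Z_{-1,n},\ W_{1,n}+W_{-1,n}).$$

Their matrices are

$$\begin{pmatrix}2n-\frac23&-\frac{14}3\alpha^2\\ -\frac{392}9\alpha^4&2n+\frac83\end{pmatrix},\qquad\begin{pmatrix}2n+\frac{10}{21}&-\frac{10}3\alpha^2\\ -\frac{64}9\alpha^4&2n+\frac{32}{21}\end{pmatrix},$$

with determinants $4(n-1)(n+2)$ and $4n(n+1)$. Our normalization removes the kernel at $n=1$. Only finitely many modes occur at each order.

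With $(x)_n$ the rising factorial, define

$$f_k=\sum_n\frac{Z_{k,n}\zeta^n}{(1/3)_n},\qquad g_k=\sum_n\frac{W_{k,n}\zeta^n}{(2/3)_n}.$$

Uniqueness in (7) gives

$$f_{-k}(\zeta)=(-1)^{k+1}f_k(-\zeta),\qquad g_{-k}(\zeta)=(-1)^kg_k(-\zeta). \tag{8}$$

By (6), these series converge in $\ell^1(\mathbb Z)$ for $|\zeta|<1$, and on $[0,1)$

$$\sum_k|f_k|=O\big((1-\zeta)^{-2/3}\big),\qquad\sum_k|g_k|=O\big((1-\zeta)^{-1/3}\big). \tag{9}$$

The Borel transforms $\hat z_k=\zeta^{-2/3}f_k/\Gamma(\frac13)$ and $\hat w_k=\zeta^{-1/3}g_k/\Gamma(\frac23)$ satisfy

$$m_k\hat z_k=\sum_j\hat w_j*\hat w_{k-j},\qquad m_k\hat w_k=\sum_j\hat z_j*\hat z_{k-j}, \tag{10}$$

where $m_k(\zeta)=(k-\zeta)^2-1$ and $*$ is convolution on $[0,\zeta]$.

On the simplex $\eta_1+\eta_2+\eta_3=1$, $\eta_i>0$, consider the symmetric signed measure

$$d\mu_z=\sum_{j+k+l=1}\hat z_j(\eta_1)\hat z_k(\eta_2)\hat z_l(\eta_3)\,d\eta_1d\eta_2 .$$

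Define $\mu_w$ in the same way. Let $\Delta$ be the middle triangle, where all $\eta_i<1/2$.

**Lemma 3.** *The bounds (9) imply $\mu_z(\Delta)+\mu_w(\Delta)=0$.*

*Proof.* Since $m_{1-j}(1-\eta)=m_j(\eta)$, equation (10) shows that the marginal density of $\eta_1$ under $\mu_z$ is

$$\nu_z(\eta)=\sum_jm_j(\eta)\,\hat z_j(\eta)\,\hat w_{1-j}(1-\eta).$$

The same calculation gives $\nu_w(\eta)=\nu_z(1-\eta)$.

Let $h(\eta)=\eta$ for $\eta<1/2$ and $h(\eta)=\eta-1$ for $\eta>1/2$. Almost everywhere, $h(\eta_1)+h(\eta_2)+h(\eta_3)$ is the indicator of $\Delta$.

Where some $\eta_i>1/2$, all three $|h(\eta_j)|$ are at most $1-\eta_i$. By (9), the marginals of $|\mu_z|$ and $|\mu_w|$ are $O((1-\eta_i)^{-1})$ there. Fubini's theorem therefore applies, and

$$\mu_z(\Delta)+\mu_w(\Delta)=3\int_0^1h(\eta)\big(\nu_z(\eta)+\nu_z(1-\eta)\big)\,d\eta .$$

This vanishes because $h(1-\eta)=-h(\eta)$. ∎

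### D. Estimates on $[0,1/2]$

Name the ten lowest modes

$$A=f_1,\quad B=f_{-1},\quad p=-f_0,\quad q=-f_2,\quad r=-f_{-2},$$

$$C=g_1,\quad D=-g_{-1},\quad P=-g_0,\quad Q=g_2,\quad R=g_{-2}.$$

Call the modes $|k|\ge3$ *high*.

Let $X\circ Y$ and $X\bullet Y$ be the averages of $X(t\zeta)Y((1-t)\zeta)$ when $t$ has the Beta$(\frac13,\frac13)$ and Beta$(\frac23,\frac23)$ law, respectively. Both products preserve positivity, and

$$\zeta^i\circ\zeta^j=\frac{(1/3)_i(1/3)_j}{(2/3)_{i+j}}\zeta^{i+j},\qquad \zeta^i\bullet\zeta^j=\frac{(2/3)_i(2/3)_j}{(4/3)_{i+j}}\zeta^{i+j}. \tag{11}$$

Equation (10) reads $m_kf_k=3\zeta\sum_j g_j\bullet g_{k-j}$ and $m_kg_k=\sum_j f_j\circ f_{k-j}$. With dots for terms containing a high mode,

$$\begin{aligned}(2-\zeta)A&=6(P\bullet C+Q\bullet D)+\cdots,&(2+\zeta)B&=6(P\bullet D+R\bullet C)+\cdots,\\ (2-\zeta)C&=\tfrac2\zeta(p\circ A+q\circ B)+\cdots,&(2+\zeta)D&=\tfrac2\zeta(p\circ B+r\circ A)+\cdots,\\ m_2Q&=A\circ A+2p\circ q+\cdots,&m_{-2}R&=B\circ B+2p\circ r+\cdots,\\ m_2q&=3\zeta(2P\bullet Q-C\bullet C)+\cdots,&m_{-2}r&=3\zeta(2P\bullet R-D\bullet D)+\cdots,\end{aligned}$$

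$$\begin{aligned}(1-\zeta^2)P&=2A\circ B+p\circ p+2q\circ r+\cdots,\\ (1-\zeta^2)p&=3\zeta(P\bullet P+2Q\bullet R-2C\bullet D)+\cdots.\end{aligned} \tag{12}$$

Let $M_X$ denote the multiplier of $X$ on the left of these equations.

The finite recursion (7) gives the following Taylor coefficients, each to within $10^{-4}$. Negative modes follow from (8).

| | $1$ | $\zeta$ | $\zeta^2$ | $\zeta^3$ | $\zeta^4$ |
|---|---|---|---|---|---|
| $A$ | 0.5593 | 0.5387 | 1.6426 | 1.4276 | |
| $p$ | 0 | 0.8481 | 0 | 2.9817 | 0 |
| $q$ | 0 | 0.0652 | 0.1840 | 0.4644 | 0.8233 |
| $f_3$ | 0 | 0.0200 | 0.0475 | 0.1026 | 0.1569 |
| $f_4$ | 0 | 0.0022 | 0.0059 | 0.0122 | 0.0190 |
| $C$ | 0.2554 | 0.2112 | 0.8502 | 0.6562 | |
| $P$ | 0.6256 | 0 | 2.1102 | 0 | |
| $Q$ | 0.1043 | 0.2432 | 0.5542 | 0.8925 | |
| $g_3$ | 0 | −0.0044 | −0.0146 | −0.0356 | |
| $g_4$ | 0 | 0.0007 | 0.0020 | 0.0041 | |

At each tabulated order, the coefficients of the $f_k$ with $k\ge5$ have absolute sum below $0.0005$. The same holds for the $g_k$.

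Write each mode as its exact Taylor polynomial plus a remainder:

$$X=T_X+e_X(\zeta)\,\zeta^{n_X}.$$

Here $n_X=4$ for $A$, $B$ and all the $g_k$, and $n_X=5$ for the other $f_k$.

**Lemma 4.** *On $[0,1/2]$ we have $e_X\in J_X$, where*

$$J_A=[0,16],\quad J_B=[0,9],\quad J_C=[-1,11],\quad J_D=[-1,6.5],\quad J_P=[2,16.5],$$

$$J_Q=[0,8],\quad J_R=[0,2.6],\quad J_p=[-3,30],\quad J_q=[-2.5,12],\quad J_r=[-2.5,3.3].$$

*Moreover, for each sign, $\sum_{\pm k\ge3}|e_{f_k}|\le2$ and $\sum_{\pm k\ge3}|e_{g_k}|\le0.8$.*

*Proof.* We assume the bounds on $[0,\zeta]$ and show that they hold strictly at $\zeta$. Under this assumption $A,B,C,D,P,Q,R,p$ and their Taylor polynomials are nonnegative.

For $X=A,C,P,Q,p,q$ put $\bar X=T_X+(\max J_X)\zeta^{n_X}$. Then $\bar A,\bar C,\bar Q,\bar q$ also majorize $B,D,R,r$ term by term. The high $f$-modes and high $g$-modes of either sign are majorized, in sum, by

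$$\bar F=.023\zeta+.055\zeta^2+.12\zeta^3+.18\zeta^4+2\zeta^5,\qquad \bar G=.006\zeta+.018\zeta^2+.042\zeta^3+.8\zeta^4 .$$

In the equation for $X$, the terms of degree below $n_X$ cancel. What remains of $M_Xe_X$ has three parts. Every constant below is a bound for a finite sum given by (11).

*(i) Taylor polynomials.* Insert the ten Taylor polynomials in the right side of (12) and subtract $M_XT_X$. Keep the degrees at least $n_X$ and divide by $\zeta^{n_X}$. To within $10^{-3}$ in each coefficient, the results are

$$\begin{aligned}s_A&=1.709+.147\zeta-.020\zeta^2,& s_C&=.734+.041\zeta-.004\zeta^2,\\ s_P&=2.274+.016\zeta^2-.001\zeta^4,& s_Q&=3.151-.808\zeta+.018\zeta^2+.009\zeta^3,\\ s_p&=3.239-.013\zeta^2,& s_q&=2.926-.714\zeta-.007\zeta^2 .\end{aligned}$$

Replacing $\zeta$ by $-\zeta$ in $s_A,s_C,s_Q,s_q$ gives $s_B,s_D,s_R,s_r$.

*(ii) Remainders of low modes.* For either product, use

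$$XY-T_XT_Y=(e_X\zeta^{n_X})Y+T_X(e_Y\zeta^{n_Y})$$

together with

$$6\zeta^4\bullet\bar P\le.95\zeta^4,\quad 6\zeta^4\bullet\bar C\le.41\zeta^4,\quad 6\zeta^4\bullet\bar Q\le.19\zeta^4,\quad 6\zeta^4\bullet T_P\ge.9\zeta^4,$$

$$2\zeta^4\circ\bar A\le.38\zeta^4,\quad 2\zeta^4\circ\bar p\le.045\zeta^5,\quad 2\zeta^4\circ\bar q\le.006\zeta^5,$$

$$2\zeta^5\circ\bar A\le.35\zeta^5,\quad 2\zeta^5\circ\bar p\le.009\zeta^4,\quad 2\zeta^5\circ\bar q\le.001\zeta^4 .$$

*(iii) High modes.* In each product below, the part of degree at least 4 is at most the stated multiple of $\zeta^4$.

| $\bar C\bullet\bar Q$ | $\bar Q\bullet\bar Q$ | $\bar G\bullet\bar P$ | $\bar G\bullet\bar C$ | $\bar G\bullet\bar Q$ | $\bar G\bullet\bar G$ |
|---|---|---|---|---|---|
| .92 | .53 | .13 | .058 | .028 | .001 |

| $\bar A\circ\bar q$ | $\bar q\circ\bar q$ | $\bar F\circ\bar p$ | $\bar F\circ\bar A$ | $\bar F\circ\bar q$ | $\bar F\circ\bar F$ |
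|---|---|---|---|---|---|
| 1.24 | .02 | .021 | .22 | .005 | .002 |

We bound in absolute value all terms containing a high mode, and those terms of (ii) in which a remainder is multiplied by $q$, $r$, $T_q$ or $T_r$. Their total is at most:

- for $A,B$: $6(.028+.001)<.18$;
- for $C,D$: $4(.005+.002)+.006\cdot16<.13$;
- for $P$: $2(.002)+.001\cdot24<.03$;
- for $Q,R$: $2(.22+.005+.002)+.001\cdot30<.49$;
- for $p$: $6(.001)<.01$;
- for $q,r$: $6(.058+.028+.001)<.53$.

Adding these errors to the range of $s_X$ gives the first interval in each row of the next table. The other terms of (ii) have nonnegative weights, and $cJ$ stands for the interval product $[0,c]\cdot J$.

| $X$ | $M_Xe_X$ lies in | hence in | $\min M_X$ |
|---|---|---|---|
| $A$ | $[1.52,1.96]+.95J_C+.41(J_P+J_Q)+.19J_D$ | $[.38,23.69]$ | 1.5 |
| $B$ | $[1.44,1.89]+.95J_D+.41(J_P+J_R)+.19J_C$ | $[.30,17.99]$ | 2 |
| $C$ | $[.60,.89]+.35(J_p+J_q)+.045J_A$ | $[-1.33,16.31]$ | 1.5 |
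| $D$ | $[.58,.87]+.35(J_p+J_r)+.045J_B$ | $[-1.35,12.93]$ | 2 |
| $P$ | $[2.24,2.31]+.38(J_A+J_B)+.009J_p$ | $[2.21,12.08]$ | .75 |
| $Q$ | $[2.26,3.65]+.38J_A+.009J_q$ | $[2.23,9.84]$ | 1.25 |
| $R$ | $[2.66,4.05]+.38J_B+.009J_r$ | $[2.63,7.50]$ | 3 |
| $p$ | $[3.22,3.25]+[.9,.95]J_P+.19(J_Q+J_R)-.41(J_C+J_D)$ | $[-2.16,21.76]$ | .75 |
| $q$ | $[2.03,3.46]+.95J_Q+.19J_P-.41J_C$ | $[-2.48,14.61]$ | 1.25 |
| $r$ | $[2.39,3.82]+.95J_R+.19J_P-.41J_D$ | $[-.28,9.84]$ | 3 |

Dividing by $M_X$ puts each $e_X$ in the interior of $J_X$. The lower bound for $e_P$ uses $M_P\le1$.

For $|k|\ge3$ we have $1/m_k\le4/21$ and $2|k|/m_k\le6\cdot4/21$. The high-mode equations therefore give

$$\sum_{\pm k\ge3}|e_{f_k}|\le\tfrac4{21}\Big[6.5(.18)+.12+3\big(1.84+.53+2(.13+.116+.056+.002)\big)\Big]<1.95,$$

$$\sum_{\pm k\ge3}|e_{g_k}|\le\tfrac4{21}\Big[6.5(.042)+.018+2.48+.02+2(.021+.44+.01+.004)\Big]<.72 .$$

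In each bracket the first two terms come from $m_k$ times the Taylor polynomial. All the bounds are thus strict at $\zeta$.

It remains to start the argument. At $\zeta=0$ the remainder equations form an affine fixed-point problem in finitely many modes. By the same estimates, the affine map sends the compact convex set defined by our bounds into its interior. Brouwer's theorem gives a fixed point there. This point is the vector of the $e_X(0)$, because the step $n=4$ of (7) is uniquely solvable. Continuity now carries the bounds to $\zeta=1/2$. ∎

### E. End of the proof

Comparing the polynomial bounds of Lemma 4 on $[0,1/2]$ gives

$$\tfrac12\le B\le A,\quad p\le1.25A,\quad 0\le q\le.41A,\quad |r|\le.2B,\quad \bar F\le\min(.09A,\,.23B),$$

$$0<C\le1.06P,\quad D\le.54P,\quad Q\le.77P,\quad R\le.17P,\quad \bar G\le\min(.11C,\,.05P).$$

Write $(XYZ)$ for the integral of $X(\eta_1)Y(\eta_2)Z(\eta_3)$ over $\Delta$. The weight is $\prod_i\big(\eta_i^{-2/3}/\Gamma(\frac13)\big)$ for $f$-modes and $\prod_i\big(\eta_i^{-1/3}/\Gamma(\frac23)\big)$ for $g$-modes. Both forms are symmetric, so

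$$\tfrac13\mu_z(\Delta)=(AAB)+(ppA)+2(pqB)+2(Aqr)+\mathcal E_z,$$

$$\tfrac13\mu_w(\Delta)=(PPC)-(CCD)+2(PQD)+2(CQR)+\mathcal E_w,$$

where $\mathcal E_z$ and $\mathcal E_w$ collect the triples containing a high mode.

Consider three indices with sum 1. If one is at least 3, another is at most $-1$. If one is at most $-3$, another is at least 2. We also have

$$\max_k|f_k|\le1.25A,\qquad\sum_{k\le-1}|f_k|\le1.43B,\qquad\sum_{k\ge2}|f_k|\le.5A,$$

$$\max_k|g_k|\le1.06P,\qquad\sum_{k\le-1}|g_k|\le.76P,\qquad\sum_{k\ge2}|g_k|\le.82P.$$

It follows that

$$|\mathcal E_z|\le2(1.25)(.09\cdot1.43+.23\cdot.5)\,(AAB)<.61\,(AAB),$$

$$|\mathcal E_w|\le2(1.06)(.11)(.76+.82)\,(PPC)<.37\,(PPC).$$

Finally, $2|(Aqr)|\le.164\,(AAB)$ and $(CCD)\le.58\,(PPC)$, while the other terms are nonnegative. Therefore

$$\tfrac13\big(\mu_z(\Delta)+\mu_w(\Delta)\big)\ge.22\,(AAB)+.05\,(PPC)>0 .$$

This contradicts Lemma 3. The second alternative of Lemma 1 cannot occur along any sequence $E_n\to0$, and the theorem is proved. ∎

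## V. Conclusions

The Hénon–Heiles system has no integrable low-energy phase. Every sufficiently small positive energy level carries a horseshoe near the separatrices, and with it infinitely many hyperbolic periodic orbits. The change seen in the sections of [1, 2] therefore does not mark the first appearance of chaos as the energy grows.

The proof uses compactness, so it gives no numerical value for $E_0$. In particular, it does not decide the level $E=1/24$ pictured in [2]. It also gives no asymptotic formula for the splitting, and does not show that the chaotic set has positive measure.
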